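\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{Prbm}{Problem}

\title[Explicit birational geometry with $(n-1)$-forms]
{Explicit birational geometry of $n$-folds of general type with a holomorphic $(n-1)$-form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $V$ be a complex nonsingular projective $n$-fold of general type whose holomorphic $(n-1)$-forms have no nonconstant common first integral. We prove that the pluricanonical map $\varphi_m$ is birational for all $m\ge (2n+2)^{4n+5}$ and that $\Vol(V)\ge (2n+2)^{-4n(n+1)}$. This applies whenever $h^{n-1,0}(V)>0$ and the canonical model is $\bQ$-factorial of Picard number one. Singly exponential bounds of this kind are false for arbitrary $n$-folds. For every $V$ with $h^{n-1,0}(V)>0$, we obtain bounds which are explicit in $n$ and in the birationality constant of a lower dimension.
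\end{abstract}
\maketitle

\section{\bf Introduction}

Let $V$ be a nonsingular projective $n$-fold of general type. We write $P_m$ for its plurigenera, $\varphi_m$ for its pluricanonical maps and $\Vol(V)$ for its canonical volume. By Hacon--M$^{\rm c}$Kernan \cite{HM}, Takayama \cite{Ta} and Tsuji \cite{Ts}, there is a least integer $r_n$ such that $\varphi_m$ is birational for all $m\ge r_n$ and all such varieties of dimension at most $n$. Their proofs give no value for it.

\begin{Prbm} Give an explicit degree from which on $\varphi_m$ is birational. \end{Prbm}
\begin{Prbm} Give an explicit positive lower bound for $\Vol(V)$. \end{Prbm}

Classically $r_1=3$ and $r_2=5$. For 3-folds, J. A. Chen and M. Chen \cite{CC} solved both problems by analyzing the baskets in Reid's Riemann--Roch formula. It is now known that $27\le r_3\le 57$ \cite{Ch}, and Bie, Du and Yu \cite{BDY1} have proved the optimal bound $\Vol(V)\ge\frac1{420}$. The hard case in \cite{CC} and \cite{BDY1} is $\chi(\OO_V)\ge2$, in which $V$ carries a holomorphic 2-form. Two of the 3-folds of minimal volume are of this kind \cite{BDY2}.

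For $n\ge4$ there is no classification of terminal singularities on which to base a theory of baskets. Moreover, any universal answer must be enormous: for large $n$, Esser, Totaro and Wang \cite{ETW} found $n$-folds with $\Vol(V)<2^{-2^{n/2}}$.

In this paper we treat the analogue of the hard case, namely $h^{n-1,0}(V)>0$, in every dimension $n\ge2$. Call $f\in\bC(V)$ a {\it first integral} if $df\wedge\omega=0$ for all $\omega\in H^0(V,\Omega^{n-1}_V)$. The first integrals form a field, and we denote its transcendence degree by $c(V)$. Thus $c(V)<n$ exactly when $h^{n-1,0}(V)>0$. Put
\begin{equation}\label{a}
a(n,0):=2n+2,\qquad a(n,c):=(2n+2)^2r_c\quad(c>0).
\end{equation}
Our main result is the following.

\begin{thm}\label{main}
Let $V$ be a nonsingular projective $n$-fold of general type with $h^{n-1,0}(V)>0$. Set $c:=c(V)$ and $N:=a(n,c)^{(4n+4)^{c+1}}$. Then
\begin{itemize}
\item[(1)] $\varphi_m$ is birational onto its image for all $m\ge 2nN+2$;
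\item[(2)] $\Vol(V)\ge N^{-n}$.
\end{itemize}
\end{thm}

Nothing is assumed about the plurigenera or about the Cartier index of a minimal model. For fixed $c$, the quantity $\log N$ is bounded by a polynomial in $n$. Hence doubly exponential behavior as in \cite{ETW} forces $c(V)\to\infty$. The bounds are numerical when $c\le3$, and in particular for all 4-folds with $h^{3,0}>0$.

\begin{cor}\label{cor}
Assume that $c(V)=0$. This holds if $h^{n-1,0}(V)>0$ and the canonical model of $V$ is $\bQ$-factorial of Picard number one. Then
\begin{itemize}
\item[(1)] $\varphi_m$ is birational onto its image for all $m\ge(2n+2)^{4n+5}$;
\item[(2)] $\Vol(V)\ge(2n+2)^{-4n(n+1)}$.
\end{itemize}
\end{cor}

\begin{exmp}
Let $Y$ be a smooth ample divisor in a hyperk\"ahler or abelian variety of dimension $n+1\ge4$ and Picard number one. Let a finite group $G$ act on $Y$, freely in codimension one and fixing a nonzero $(n-1)$-form. If $Y/G$ has canonical singularities, then Corollary \ref{cor} applies to its resolution, whatever the order of $G$.
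\end{exmp}

Let us state the limits of these results. They say nothing when $h^{n-1,0}(V)=0$, and we do not expect the constants to be optimal. They bring no improvement for $n=3$; in particular, we do not decide whether $r_3=27$.

The main idea is to play two estimates against each other. Suppose for simplicity that $c(V)=0$, and let $e$ be the least positive integer with $P_e>0$. An $(n-1)$-form is a vector field with values in $K_V$. Taking Schwarzian derivatives along it, we turn a single pluricanonical form into a generically finite linear system. This gives
$$\Vol(V)\ge \big(6(n+1)(e+1)\big)^{-n}.$$
In the other direction, we construct a non-klt point on the cone over the canonical model. The cone has dimension $n+1$, and the outcome is
$$e\le(2n^2+2n+1)\big(1+(n+1)\Vol(V)^{-\frac1{n+1}}\big).$$
Since $\frac n{n+1}<1$, the two inequalities together bound $e$ and $\Vol(V)$.

Several ingredients come from earlier work. Holomorphic forms were used to bound volumes by M. Chen and Z. Jiang \cite{CJ}. The closest work is \cite{BDY1}, on 3-folds. From it we take the notion of a visible divisor, its detection by a Hodge pairing, and the idea of differentiating pluricanonical forms along a form of degree $n-1$. Projective connections along foliations are studied in \cite{DG}, and positivity of direct images was applied to characteristic foliations in \cite{HV}. We also use Bott's vanishing argument \cite{Bo}, and the method of cutting down log canonical centers \cite{AS,HM,Ta,Ts}.

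The paper is organized as follows. In Section 2 we attach a projective connection to an $(n-1)$-form. In Section 3 we use it to produce linear systems from rational canonical forms. Section 4 contains the nonvanishing theorem on the cone. The main results are proved in Section 5.

We work over $\bC$ and use the existence of canonical models \cite{BCHM}. For $\bQ$-divisors, $D\preceq D'$ means that $D'-D$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor. A {\it cover} of $V$ is a nonsingular projective variety with a generically finite morphism onto $V$. Our general reference is \cite{La}.

\section{\bf Holomorphic forms and projective connections}

\begin{setup}\label{sesh}{\bf Positivity at a very general point.}
Let $D$ be a $\bQ$-divisor on a normal projective variety $T$. We write $\varepsilon(D)\ge1$ if the following holds for a very general point $w\in T$: for every irreducible curve $C\ni w$ and every $\sigma<1$, there is an effective $D'\sim_{\bQ}D$ with $C\not\subset\operatorname{Supp}D'$ and $\mult_wD'\ge\sigma$.

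This is the case if $|D|$ defines a generically finite map. The property passes from $D$ to any $D'\succeq D$. It is preserved by birational push-forward, by pull-back to a cover, and by restriction to a very general fiber of a fibration. If $D$ is $\bQ$-Cartier, it implies $D\cdot C\ge\mult_wC$ for all $C\ni w$. For ample $D$, this says that the Seshadri constant at $w$ is at least $1$.
\end{setup}

\begin{setup}\label{nadel}{\bf Nadel vanishing.}
Let $W$ be a normal projective variety, $L$ an integral $\bQ$-Cartier divisor, and $\Theta$ an effective $\bQ$-Cartier $\bQ$-divisor with $L-\Theta$ nef and big. Then the sections of $K_W+L$ take arbitrary values at any finite set of smooth points of $W$ which are isolated non-klt points of $\Theta$. Indeed, for a log resolution $\mu:W'\to W$, the subsheaf $\mu_*\OO(K_{W'}+\lceil\mu^*(L-\Theta)\rceil)$ of $\OO(K_W+L)$ has no higher cohomology. On the smooth locus it is given by the multiplier ideal of $\Theta$.
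\end{setup}

\begin{lem}\label{bir}
If $\varepsilon(\lambda K_V)\ge1$, then $\Vol(V)\ge\lambda^{-n}$ and $\varphi_m$ is birational for all $m>2n\lambda+1$.
\end{lem}

\begin{proof}
On the canonical model $X$, the Seshadri constant of $K_X$ at a very general point $x$ is at least $1/\lambda$. This gives the volume bound. For rational $\delta>0$, it also gives an effective $\Theta_x\sim_{\bQ}(n\lambda+\delta)K_X$ which has $x$ as an isolated non-klt point and avoids any other given point. Apply \ref{nadel} to $\Theta_x+\Theta_y$ and $L=(m-1)K_X$.
\end{proof}

\begin{setup}{\bf Visible divisors} (cf. \cite[Section 4]{BDY1}).
Let $Y$ be a nonsingular projective $n$-fold and $0\ne\omega\in H^0(Y,\Omega_Y^{n-1})$. Since $\omega$ is closed, the number
$$\deg_\omega D:=i^{(n-1)^2}\int_Yc_1(D)\wedge\omega\wedge\bar\omega$$
is defined for every divisor class $D$. A prime divisor $D$ is {\it visible} if $\omega$ restricts to a nonzero form on it, and {\it invisible} otherwise. Accordingly $\deg_\omega D>0$ or $\deg_\omega D=0$.

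A nonzero rational $n$-form $\eta$ defines a derivation $\omega/\eta$ of $\bC(Y)$ by
$$df\wedge\omega=(\omega/\eta)(f)\,\eta .$$
If $\nu$ is a local generator of $K_Y$, then $\partial:=\omega/\nu$ is a regular vector field. The divisor $\{z=0\}$ is visible exactly when $\partial z$ does not vanish identically on it.
\end{setup}

\begin{lem}\label{vis}
\begin{itemize}
\item[(1)] If $D$ is big, then $\deg_\omega D>0$.
\item[(2)] A nonconstant $f\in\bC(Y)$ satisfies $df\wedge\omega=0$ if and only if its polar divisor has $\deg_\omega=0$.
\item[(3)] If $Y\to X$ is a birational morphism and $X$ has canonical singularities, then its exceptional divisors are invisible.
\item[(4)] On a cover $Y'$ of $Y$, the common first integrals of the forms pulled back from $Y$ are algebraic over the first integrals of $Y$. In particular $c(Y')\le c(Y)$.
\end{itemize}
\end{lem}

\begin{proof}
For (1), write $D$ as an ample plus an effective $\bQ$-divisor. In (2), both conditions say that all components of a general level set of $f$ are invisible. The divisors in (3) are uniruled \cite[Theorem 2]{Ka1}, so their resolutions carry no holomorphic form of top degree. For (4), a derivation of $\bC(Y)$ whose extension kills $f$ also kills the coefficients of the minimal polynomial of $f$.
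\end{proof}

\begin{setup}{\bf The Schwarzian.}
By a {\it root form} we mean a formal root $\eta=s^{1/r}$ of a nonzero rational $r$-canonical form $s$. Its orders along divisors are rational numbers. For root forms $\eta$ and $\eta'=g\eta$, put $\xi=\omega/\eta$ and
$$S(\eta',\eta):=\Big(\xi^2\log g-\tfrac12(\xi\log g)^2\Big)\eta^2 .$$
This does not depend on the branches of the roots, so it is a rational bicanonical form. Since $\omega/\eta'=g^{-1}\xi$, a direct calculation gives
\begin{equation}\label{cocycle}
S(\eta'',\eta)=S(\eta'',\eta')+S(\eta',\eta).
\end{equation}
\end{setup}

\begin{prop}\label{conn}
Assume that $Y$ is of general type. One can attach to each root form $\eta$ a rational bicanonical form $q_\omega(\eta)$ with the following properties. Let $D$ be a prime divisor and $k=\ord_D\eta$.
\begin{itemize}
\item[(1)] We have $\ord_Dq_\omega(\eta)\ge-2$, and $\ord_Dq_\omega(\eta)\ge0$ if $k=0$.
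\item[(2)] If $D$ is visible and $k>0$, then $\ord_Dq_\omega(\eta)=-2$.
\end{itemize}
\end{prop}

\begin{proof}
After blowing up, we may assume that $Y$ has a morphism to its canonical model $X$. Cover $X$ by affine open sets $U_i$ on which $\OO(rK_X)$ has a generator $\sigma_i$, and set $\eta_i=\sigma_i^{1/r}$. The form $S(\eta_i,\eta_j)$ is regular on the smooth locus of $U_i\cap U_j$. By \eqref{cocycle}, these forms are a cocycle with values in $\OO(2K_X)$. The Kawamata--Viehweg theorem gives $H^1(X,\OO(2K_X))=0$. So $S(\eta_i,\eta_j)=q_i-q_j$ with $q_i\in H^0(U_i,2K_X)$, and
$$q_\omega(\eta):=q_i+S(\eta,\eta_i)$$
does not depend on $i$.

Let $\nu$ generate $K_Y$ at the generic point of $D=\{z=0\}$, and suppose that this point lies over $U_i$. We claim that $q_\omega(\nu)=q_i-S(\eta_i,\nu)$ is regular there. The form $q_i$ is regular because $X$ is canonical. Write $\eta_i=g\nu$ and $\partial=\omega/\nu$. If $D$ is not exceptional, then $g^r$ is a unit. If $D$ is exceptional, then $z$ divides $\partial z$ by Lemma \ref{vis}(3). In both cases $\partial\log g$ is regular, and the claim follows.

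Finally, $q_\omega(\eta)=q_\omega(\nu)+S(\eta,\nu)$. The last term is regular if $k=0$. In general it equals
$$\Big(-k\big(1+\tfrac k2\big)\frac{(\partial z)^2}{z^2}+O(z^{-1})\Big)\nu^2 .$$
This proves both statements.
\end{proof}

\section{\bf Rational canonical forms}

The purpose of this section is to prove the following theorem.

\begin{thm}\label{key}
Let $Y$ be a nonsingular projective $n$-fold of general type with $c(Y)\le c<n$. Let $Z$ be the divisor of zeros of a nonzero rational $n$-form $\eta$. Then $\varepsilon(a(n,c)Z)\ge1$.
\end{thm}

We need a consequence of weak semistable reduction.

\begin{lem}\label{ss}
Let $Y\dashrightarrow B$ be a dominant map whose geometric generic fiber $G$ is integral and of general type. Then there is a flat morphism $g:Y'\to B'$ of projective varieties, with reduced fibers, such that:
\begin{itemize}
\item[(i)] $B'$ is nonsingular, $\bC(B')$ is finite over $\bC(B)$, and $Y'$ is birational over $B'$ to the base change of $Y$;
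\item[(ii)] $Y'$ has Gorenstein canonical singularities;
\item[(iii)] $\kappa(Y',K_{Y'/B'})\ge\dim G$.
\end{itemize}
\end{lem}

\begin{proof}
By the definition of variation, after a finite extension of $\bC(B)$ our family is birationally pulled back from a family $g_1:Y_1\to B_1$ of maximal variation. By \cite[Theorem 0.3]{AK}, we may take $g_1$ weakly semistable. Such a morphism is flat with reduced fibers, and its total space is Gorenstein canonical \cite[Section 6]{AK}.

For a family of maximal variation with fibers of general type, Koll\'ar \cite{Ko1} proves that $g_{1*}\OO(mK_{Y_1/B_1})$ is big for some $m$. Hence $K_{Y_1/B_1}\succeq g_1^*A$ for an ample $\bQ$-divisor $A$. Being also relatively big, $K_{Y_1/B_1}$ is big. (If $B_1$ is a point, this is clear.)

Choose $B'$ with a surjective morphism to $B_1$ such that the preimage of the boundary has normal crossings. Then $Y':=Y_1\times_{B_1}B'\to B'$ is again weakly semistable \cite[Section 6]{AK}, and $K_{Y'/B'}$ is the pull-back of $K_{Y_1/B_1}$.
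\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix a basis $\{\omega_j\}$ of $H^0(Y,\Omega_Y^{n-1})$. Put
$$\xi_j:=\omega_j/\eta,\qquad \phi_j:=q_{\omega_j}(\eta)/\eta^2\in\bC(Y).$$

\noindent{\bf Step 1.} {\it Functions with bounded poles.}
Let $D$ be a prime divisor and $k=\ord_D\eta$. By Proposition \ref{conn}, $\phi_j$ is regular along $D$ if $k\le0$, and $\ord_D\phi_j\ge-2-2k\ge-4k$ if $k\ge1$. The vector field $\xi_j$ is regular along $D$ if $k\le0$. If $k\ge1$, it lowers orders along $D$ by at most $k+1\le2k$. Therefore
\begin{equation}\label{words}
\xi_{j_1}\cdots\xi_{j_l}\phi_j\in H^0\big(Y,\OO((2n+2)Z)\big)\qquad(0\le l\le n-1).
\end{equation}
Let $M_p$ be the algebraic closure in $\bC(Y)$ of the field generated by these functions with $l<p$, and set $M:=M_n$. If $M=\bC(Y)$, then $|(2n+2)Z|$ is generically finite and we are done.

So assume $M\ne\bC(Y)$. Then two consecutive terms of $\bC=M_0\subset M_1\subset\dots\subset M_n$ coincide. Since $\xi_jM_p\subset M_{p+1}$, the chain is constant from there on, and $M$ is stable under every $\xi_j$. Let $Y\dashrightarrow B$ be the fibration with $\bC(B)=M$. Its general fiber $G$ is of general type. Call a prime divisor {\it horizontal} if its valuation is trivial on $M$.

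\medskip
\noindent{\bf Step 2.} Fix $\omega=\omega_j$, $\xi=\xi_j$ and $\phi=\phi_j$. We claim that {\it $\xi|_M\ne0$, and that $\ord_D\eta=0$ for every horizontal visible divisor $D$.}

Since $\deg_\omega Z\ge\deg_\omega K_Y>0$, the divisor $Z$ has a visible component. By Proposition \ref{conn}(2), $\phi$ has a pole along each such component. So none of them is horizontal, and $\xi\phi\ne0$ by Lemma \ref{vis}(2). If $\eta$ has a pole along $D$, then $\phi$ is regular and $\xi$ vanishes along $D$. So the nonzero element $\xi\phi\in M$ vanishes along $D$, and $D$ is not horizontal. The claim follows.

\medskip
\noindent{\bf Step 3.} {\it We show that $\dim G\le c$.}
Take $g:Y'\to B'$ as in Lemma \ref{ss}. We pull $\omega$, $\eta$ and $\xi$ back to $Y'$, and compute $\deg_\omega$ on a resolution. Consider a horizontal visible divisor of $Y'$. Being visible, it has a divisor as its center on $Y$. Being horizontal, it is unramified over that divisor. Hence the claim of Step 2 also holds on $Y'$.

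The nonzero rational vector field $\xi|_{\bC(B')}$ spans a saturated invertible subsheaf $\mathcal T\subset T_{B'}$. On a small open set $U\subset B'$, choose generators $\theta_U$ of $\mathcal T$ and $\mu_U$ of $K_{B'}$. Write $\xi|_{\bC(B')}=h_U\theta_U$ and put $\eta_U:=h_U\eta$. Then
\begin{equation}\label{dy}
dy\wedge\omega=\theta_U(y)\,\eta_U\qquad\text{for all }y\in\bC(B').
\end{equation}

Let $D$ be a prime divisor on $g^{-1}(U)$. By flatness, $g(D)$ has codimension at most one, so $\theta_U$ does not vanish at its generic point. Choosing a regular function $y$ there for which $\theta_U(y)$ is a unit, we see from \eqref{dy} that $\ord_D\eta_U\ge0$.

If $D$ is visible, then $\ord_D\eta_U=0$. For horizontal $D$, this is Step 2. Otherwise, let $y$ be a local equation of $g(D)$. It is a local equation of $D$, because the fibers are reduced. So $dy\wedge\omega$ does not vanish along $D$, and \eqref{dy} applies again.

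Thus the divisors $\dv\eta_U$ glue to an effective Cartier divisor $E$ with invisible components, and
$$K_{Y'/B'}\sim E-g^*\mathcal N,\qquad \mathcal N:=K_{B'}\otimes\mathcal T.$$
By Lemma \ref{vis}(3), $\deg_\omega E=0$.

To compute $\deg_\omega g^*\mathcal N$, we follow Bott. Let $\delta_U$ be the divergence of $\theta_U$ with respect to $\mu_U$. On an overlap, write $\theta_U=u\theta_{U'}$ and $\mu_U=u'\mu_{U'}$. Then $\eta_U=u^{-1}\eta_{U'}$ and $\delta_U=u\big(\delta_{U'}+\theta_{U'}\log(uu')\big)$. So \eqref{dy} gives
$$\delta_U\eta_U-\delta_{U'}\eta_{U'}=d\log(uu')\wedge\omega .$$
The functions $uu'$ are transition functions of $\mathcal N$. The forms $\delta_U\eta_U$ remain regular on a resolution, since $Y'$ is canonical. Hence $c_1(g^*\mathcal N)\wedge\omega=0$ in $H^1(\Omega^n)$ of the resolution, and $\deg_\omega g^*\mathcal N=0$.

We have shown that $\deg_{\omega_j}K_{Y'/B'}=0$ for every $j$. By Lemma \ref{vis}(2), the ratio $f$ of any two nonzero sections of $mK_{Y'/B'}$ satisfies $df\wedge\omega_j=0$ for every $j$. Lemmas \ref{ss}(iii) and \ref{vis}(4) now give $\dim G\le c$. If $c=0$, this is a contradiction, and the theorem is proved in that case.

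\medskip
\noindent{\bf Step 4.} {\it The case $c>0$.}
Choose a nonsingular birational model $f:Y^+\to B$ of our fibration such that $Y^+$ dominates $Y$ and every divisor whose image in $B$ has codimension at least two is exceptional over $Y$ \cite[Lemma 7.3]{Vi}. We may assume that $1$ and the functions \eqref{words} define a morphism on $B$. Let $A$ be the pull-back of a hyperplane. It is free and big, and the push-forward of $f^*A$ to $Y$ is $\preceq(2n+2)Z$. Since $\dim B<n$, we have $|K_B+nA|\ne\emptyset$ by \ref{nadel}.

Put $r=r_c$. The sheaf $f_*\OO(rK_{Y^+/B})$ is weakly positive \cite{Vi}. So for some $l>0$, its $l$-th reflexive symmetric power twisted by $lA$ is generically generated. Let $w$ be very general and let $G$ be the fiber through $w$. It follows that for each $\sigma\in H^0(G,rK_G)$, the power $\sigma^l$ extends to a section of
$$l\big(rK_{Y^+}+(nr+1)f^*A\big)+E^+,$$
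where $E^+$ is exceptional over $Y$ and disjoint from $G$.

Let $C\ni w$ be a curve. If $C\subset G$, choose $\sigma$ vanishing at $w$ but not on $C$, which is possible since $|rK_G|$ is birational. Choose also a member of $f^*|A|$ avoiding $w$. If $C\not\subset G$, choose $\sigma$ with $\sigma(w)\ne0$, and a member of $f^*|A|$ through $w$ not containing $C$. Pushing forward to $Y$, we obtain
$$\varepsilon\big(rK_Y+(nr+2)(2n+2)Z\big)\ge1.$$
Since $K_Y\preceq Z$ and $r+(nr+2)(2n+2)\le(2n+2)^2r$, we are done.
\end{proof}

\begin{cor}\label{one}
Let $V$ be as in Theorem \ref{main} and put $a=a(n,c)$. If $P_e>0$ for some $e>0$, then $\varepsilon\big(3a(e+1)K_V\big)\ge1$.
\end{cor}

\begin{proof}
Take $0\ne s\in H^0(V,eK_V)$ and $0\neq\omega\in H^0(V,\Omega_V^{n-1})$. By Proposition \ref{conn},
$$s':=s^2q_\omega(s^{1/e})\in H^0\big(V,(2e+2)K_V\big).$$
The big divisor $\dv s$ has a visible component $D$, say of multiplicity $l$. Then $\ord_Ds'=2l-2$. So the rational function $f=(s')^e/s^{2e+2}$ has order $-2e-2l\ne0$ along $D$. Therefore $\eta:=d\log f\wedge\omega$ has a pole along $D$, and in particular is nonzero. All its poles are simple and lie on $\dv(ss')$. So its divisor of zeros is at most $\dv(ss'\eta)\sim(3e+3)K_V$. Now apply Theorem \ref{key}.
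\end{proof}

\section{\bf Nonvanishing on the canonical cone}

In this section $V$ is as in Theorem \ref{main}, $a=a(n,c)$ and $v=\Vol(V)$. We fix an integer $b\ge a$ and make the following assumption, which will be verified in Section 5.

\begin{setup}\label{ass}{\bf Assumption.}
Let $T_0\subset V$ be any subvariety through a very general point, with $0<\dim T_0<n$. Then $\varepsilon(bK_{\widetilde T_0})\ge1$ on a resolution $\widetilde T_0$.
\end{setup}

\begin{setup}{\bf The cone.}
Let $X$ be the canonical model of $V$. With a variable $t$ of degree one, put
$$\pi:W:=\operatorname{Proj}_X\Big(\bigoplus_{m\ge0}\OO_X(mK_X)\Big)[t]\longrightarrow X.$$
Locally over $X$, this is a cyclic quotient of the product of the index one cover with $\bP^1$, by an action which is free in codimension one. So $W$ is klt. Let $X_0$ be the zero section and $H=\{t=0\}$ the section at infinity. A local generator $\sigma$ of $\OO(rK_X)$ defines a function $\tau_\sigma$ on $W$ with divisor $r(X_0-H)$ over its domain. The divisors $X_0$ and $H$ are $\bQ$-Cartier, and
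$$H\sim X_0+\pi^*K_X,\qquad K_W\sim\pi^*K_X-X_0-H\sim-2X_0 .$$
Since $H|_H=K_X$, the divisor $H$ is nef and $H^{n+1}=v$. For $0<\epsilon<1$, the $\bQ$-divisor
$$A:=H-\epsilon X_0\sim_{\bQ}(1-\epsilon)H+\epsilon\pi^*K_X$$
is ample, and $\pi^*K_X\preceq A$. Finally,
\begin{equation}\label{adj}
H^0(W,K_W+kH)=\bigoplus_{m=2}^kH^0(X,mK_X).
\end{equation}
\end{setup}

\begin{thm}\label{nonv}
Under Assumption \ref{ass}, we have $P_e>0$ for some integer $e$ with
$$2\le e\le(nb+1)\big(1+(n+1)v^{-\frac1{n+1}}\big).$$
\end{thm}

\begin{proof}
Fix a rational number $\gamma>(n+1)v^{-1/(n+1)}$. Choose a rational $\epsilon\le\frac12$ so small that $(\gamma A)^{n+1}>(n+1)^{n+1}$.

\medskip
\noindent{\bf Step 1.} Let $z\in W$ be very general. By the usual dimension count and tie breaking, there is an effective $\Delta\sim_{\bQ}\gamma'A$, with $\gamma'<\gamma$, such that $(W,\Delta)$ is log canonical near $z$ and has there a unique log canonical place. Its center $T$ contains $z$. If $T=\{z\}$, we pass to Step 4 with $\Theta=\Delta$. So assume $\dim T>0$.

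Let $T^\nu$ be the normalization of $T$. Subadjunction (\cite{Ka2}, \cite[Theorem 8.6.1]{Ko2}) says that, for such a center, $K_{T^\nu}\preceq(K_W+\Delta+A')|_{T^\nu}$ for every ample $\bQ$-divisor $A'$. Thus
\begin{equation}\label{sub}
K_{T^\nu}\preceq(\gamma A-2X_0)|_{T^\nu}.
\end{equation}

\noindent{\bf Step 2.} Put $\beta=b(\gamma+1)$. We claim that
\begin{equation}\label{curves}
\beta A\cdot C\ge\mult_wC
\end{equation}
for every curve $C\subset T$ through a very general point $w\in T$. Set $T_0=\pi(T)$. It passes through a very general point of $X$. There are three cases.

\smallskip
{\bf Case 1.} {\it $T\to T_0$ is generically finite and $T_0\ne X$.}
Pluricanonical forms pull back from $\widetilde T_0$ to a resolution of $T$. So Assumption \ref{ass} gives $\varepsilon(bK_{T^\nu})\ge1$, and \eqref{sub} implies the claim.

\smallskip
{\bf Case 2.} {\it $T\to T_0$ is generically finite and $T_0=X$.}
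Take a resolution $Y$ of $T^\nu$ which is a cover of $V$. The tautological rational section of $\pi^*K_X$, with divisor $H-X_0$, induces a nonzero rational $n$-form $\eta$ on $Y$. Locally over $X$ we have $\eta^r=\sigma/\tau_\sigma$. Since $X$ is canonical, $\sigma$ is regular on $Y$. So the polar divisor of $\eta$ is at most the pull-back of $X_0$. By \eqref{sub}, the divisor of zeros $Z$ of $\eta$ has push-forward
$$Z_{T^\nu}\preceq K_{T^\nu}+X_0|_{T^\nu}\preceq\gamma A|_{T^\nu}.$$
Theorem \ref{key} and Lemma \ref{vis}(4) give $\varepsilon(aZ)\ge1$. The claim follows, as $a\le b$.

\smallskip
{\bf Case 3.} {\it $T=\pi^{-1}(T_0)$, so that $T_0\ne X$.}
If $C$ is the fiber of $\pi$ through $w$, then $C$ is smooth and $A\cdot C\ge\frac12$, so \eqref{curves} holds. Otherwise $\pi(C)$ is a curve through a very general point of $T_0$. Let $\alpha$ be a regular $m$-canonical form on $\widetilde T_0$. Then $\alpha\otimes(\frac1r\,d\log\tau_\sigma)^m$ is an $m$-canonical form on $T^\nu$ which does not depend on $\sigma$. It is regular away from $X_0+H$, and its poles are at most $m(X_0+H)|_{T^\nu}$. Near $w$ the map $T\to T_0$ is smooth, and the divisor of this form is the pull-back of $\dv\alpha$. By \eqref{sub},
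$$K_{T^\nu}+(X_0+H)|_{T^\nu}\preceq(\gamma A+\pi^*K_X)|_{T^\nu}\preceq(\gamma+1)A|_{T^\nu}.$$
So Assumption \ref{ass}, applied to the curve $\pi(C)$, gives \eqref{curves}.

\medskip
\noindent{\bf Step 3.} By \eqref{curves}, the Seshadri constant of $A|_T$ at $w$ is at least $1/\beta$. Choose a rational $\beta'>n\beta$ with $\gamma'+\beta'<\gamma+n\beta$. Recall that $\dim T\le n$. For large and divisible $m$, the sections of $m\beta'A|_T$ which vanish to order greater than $m\dim T$ at $w$ have $w$ as their only base point. By Serre's theorems, we may assume that they lift to $W$ and that $\mathcal I_T(m\beta'A)$ is globally generated. So the linear system of all their lifts also has base locus $\{w\}$. Let $D$ be a general member and put
$$\Theta:=(1-\delta)\Delta+\tfrac1mD,\qquad 0<\delta\ll1.$$
Since $w$ is general in $T$, the pair $(W,\Delta)$ is log canonical near $w$, and $(W,\Theta)$ is not klt at $w$ by \cite[Lemma 10.4.10]{La}. By Bertini's theorem, $(W,\Theta)$ is klt on a punctured neighborhood of $w$.

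\medskip
\noindent{\bf Step 4.} We now have $\Theta\sim_{\bQ}\gamma''A$, with $\gamma''<\gamma+n\beta$, which has an isolated non-klt point at a smooth point of $W$ outside $X_0$. Apply \ref{nadel} to $\Theta+\gamma''\epsilon X_0\sim_{\bQ}\gamma''H$ and $L=kH$, where $k=\lceil\gamma+n\beta\rceil$. By \eqref{adj}, $P_e>0$ for some $e$ with
$$2\le e\le\gamma+n\beta+1=(nb+1)(\gamma+1).$$
Letting $\gamma$ decrease to $(n+1)v^{-1/(n+1)}$ finishes the proof.
\end{proof}

\section{\bf Main results on $n$-folds of general type}

By Lemma \ref{bir}, Theorem \ref{main} follows from the next statement.

\begin{thm}\label{final}
In the situation of Theorem \ref{main}, $\varepsilon(NK_V)\ge1$.
\end{thm}

\begin{proof}
We argue by induction on $n$. For a curve of general type, $\varepsilon(K)\ge1$ is clear. Put
$$a=a(n,c),\qquad b=a^{(4n+4)^c},\qquad\text{so that }N=b^{4n+4}.$$

\noindent{\bf Step 1.} {\it Assumption \ref{ass} holds.}
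The subvarieties of $V$ form countably many families. So it is enough to treat a very general member of a family which covers $V$. Cut the parameter space by very general hyperplanes and resolve singularities. We obtain a cover $Y$ of $V$ and a fibration $f:Y\to B$, with $\dim B>0$, whose very general fiber $F$ is birational to the member in question. This fiber is of general type. Let $\Omega$ be the space of $(n-1)$-forms on $Y$ pulled back from $V$.

Suppose first that $\eta:=dy\wedge\omega\ne0$ for some $y\in\bC(B)$ and $\omega\in\Omega$. The poles of $\eta$ do not meet $F$, so its divisor of zeros satisfies $Z|_F\sim K_F$. Theorem \ref{key} gives $\varepsilon(aZ)\ge1$. Hence $\varepsilon(aK_F)\ge1$.

Otherwise, every element of $\bC(B)$ is a common first integral of $\Omega$. By Lemma \ref{vis}(4), this forces $c\ge d:=\dim B$. In local coordinates $y_1,\dots,y_d$ on $B$, each $\omega\in\Omega$ is of the form $dy_1\wedge\dots\wedge dy_d\wedge\omega'$. Here $\omega'$ restricts to a well defined holomorphic form of degree $\dim F-1$ on $F$, which is nonzero if $\omega\neq 0$. On the geometric generic fiber, the common first integrals of the forms $\omega'$ are algebraic over those of $\Omega$, as in Lemma \ref{vis}(4). So they have transcendence degree $c-d$ over $\overline{\bC(B)}$. A very general fiber, with these forms, is obtained from the geometric generic fiber by an isomorphism of ground fields. Hence $c(F)\le c-d$, which is less than both $c$ and $\dim F$. The function \eqref{a} is nondecreasing in both variables, so the induction hypothesis gives $\varepsilon(bK_F)\ge1$.

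\medskip
\noindent{\bf Step 2.} Let $e$ be given by Theorem \ref{nonv} and put $\lambda=3a(e+1)$. By Corollary \ref{one}, $\varepsilon(\lambda K_V)\ge1$. So $\Vol(V)\ge\lambda^{-n}$ by Lemma \ref{bir}. Substituting this in Theorem \ref{nonv}, we get
$$e+1\le(nb+2)(n+2)\lambda^{\frac n{n+1}}.$$
Multiply by $3a$ and use $b\ge a\ge2n+2\ge6$. This gives
$$\lambda^{\frac1{n+1}}\le3a(nb+2)(n+2)\le(3n+1)(n+2)ab\le(2n+2)^2ab\le b^4.$$
Thus $\lambda\le b^{4n+4}=N$, and $\varepsilon(NK_V)\ge1$.
\end{proof}

\begin{setup}{\bf Proof of Corollary \ref{cor}.}\end{setup}
\begin{proof}
If $c(V)=0$, then $N=(2n+2)^{4n+4}$ and $2nN+2\le(2n+2)^{4n+5}$. So both statements follow from Theorem \ref{main}.

Now assume that there is a nonzero $\omega\in H^0(V,\Omega_V^{n-1})$ and that the canonical model $X$ is $\bQ$-factorial of Picard number one. We may assume that $\mu:V\to X$ is a morphism. Let $D$ be a general level set of a nonconstant $f\in\bC(V)$. Then $\mu_*D$ is nonzero and effective, hence ample. By Lemma \ref{vis}(3) and (1),
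$$\deg_\omega D=\deg_\omega\mu^*\mu_*D>0.$$
So $df\wedge\omega\ne0$ by Lemma \ref{vis}(2). Hence $c(V)=0$.
\end{proof}

\end{document}
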